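# Greedy is optimal for Uniform Decision Tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Uniform Decision Tree, one must identify a uniformly random one of $m$ hypotheses using as few tests as possible on average. The greedy algorithm is an $O(\log m/\log\log m)$-approximation. The best known hardness factor has been $4-\varepsilon$ since 2007, and the existence of a constant-factor approximation has been open. We show that every constant factor is NP-hard. We also show that no polynomial-time algorithm achieves ratio $o(\log m/\log\log m)$ unless the Exponential Time Hypothesis fails, so greedy is optimal up to a constant factor. The same lower bounds hold for Pandora's Box with correlated values.

## 1. Introduction

An instance of **Uniform Decision Tree (UDT)** consists of a set $H$ of $m$ hypotheses and an explicit list of tests $H\to\{0,1\}$. Every two hypotheses are separated by some test. A solution is a decision tree over the tests that sends distinct hypotheses to distinct leaves. Its cost is the average depth of a hypothesis, and OPT denotes the minimum cost. Logarithms are in base 2.

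### Previous results

UDT is NP-hard [HR76]. Kosaraju, Przytycka and Borgstrom [KPB99] showed that greedily choosing the most balanced test gives an $O(\log m)$-approximation. The best previous bounds are as follows.

- **Upper bound.** Li, Liang and Mussmann [LLM20] proved that greedy has ratio $O(\log m/\log \mathrm{OPT})$, which is $O(\log m/\log\log m)$. They also gave an $O(1/\alpha)$-approximation in time $2^{\tilde O(m^\alpha)}$.
- **Lower bound.** Chakaravarthy, Pandit, Roy, Awasthi and Mohania [CPRAM07] proved that ratio $4-\varepsilon$ is NP-hard, allowing multiway tests. They asked whether the gap to the upper bound could be narrowed.

Chawla, Gergatsouli, McMahan and Tzamos [CGMT23] call constant-factor approximation of UDT a long-standing open problem. They show that it is equivalent to the same question for Pandora's Box with correlations. Szyfelbein's 2026 account [Szy26] still gives the bound of [LLM20] for this case. (As I recall, an earlier version of that preprint announced a constant factor. The current version claims only logarithmic ratios.)

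For non-uniform priors, $\Omega(\log m)$ hardness follows from Set Cover by putting almost all the mass on one hypothesis [CPRAM07]. This argument fails under the uniform prior, where the last few uncovered elements barely affect the average.

### New results

**Theorem 1.** Under the Exponential Time Hypothesis (ETH), UDT has no polynomial-time approximation with ratio $o(\log m/\log\log m)$. Under the weaker assumption $\mathrm{FPT}\ne\mathrm{W[1]}$, it has none with ratio $\log m/(f(m)\log\log m)$, for any computable, nondecreasing, unbounded $f$.

Together with [LLM20], this determines the best polynomial-time ratio to be $\Theta(\log m/\log\log m)$. The same holds for tests with any fixed number of outcomes, since the upper bound covers that case.

**Theorem 2.** Approximating UDT within any constant factor is NP-hard.

Theorem 2 is also best possible. As noted in [LLM20], their subexponential algorithm implies that, under ETH, no ratio tending to infinity is NP-hard.

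**Corollary 3.** Both theorems also hold for the following problems, where $m$ is the number of explicitly listed scenarios and the benchmark is the optimal fully adaptive policy:

- Pandora's Box with correlated values;
- Min-Sum Set Cover with Feedback;
- Scenario Submodular Cover with goal value $Q=1$.

These problems have $O(\log m)$-approximations [CGMT23, GHKL16], so the corollary is tight up to a factor $\log\log m$. For the first two, the previous hardness factor was $4-\varepsilon$; see [CGMT23].

### Approach and credits

Our construction has a parallel in the Scenario Submodular Cover algorithms of Grammel, Hellerstein, Kletenik and Lin [GHKL16]. When scenarios are listed explicitly, covering and identification can be fused into one task: their OR construction makes progress by covering *or* by eliminating scenarios. Following [CLS14], they analyze a tree along its *backbone*, the path of least informative answers, and count the departures from it.

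To prove lower bounds, we fuse a covering problem into an identification problem, so that a tree can finish only by finding a cover. A tree that knows a clique in the input graph finds a cover after opening a constant number of "locks". Without a clique it must eliminate scenarios, which requires opening $\Omega(\log m/\log\log m)$ locks. Counting departures from the backbone shows that each lock is expensive.

We borrow the following ideas.

- Lemma 4 is a binary-test version of the reduction from covering to identification in [CGMT23].
- Encoding Clique as a vector sum is standard; see [ALW14].
- Creating a gap by hashing appears in work on parameterized Set Cover [KLM19, GR26, LZ26]. Those results concern covering every element. We need every cheap adaptive strategy to fail with constant probability.
- To obtain this, we hide hash values behind random encodings, as in Shoup's generic group model [Sho97].
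- Theorem 2 amplifies the Lund–Yannakakis reduction [LY94] by a product. Related amplifications are known for the different problem of minimizing the size of a tree that computes a given function [Sie08, KST24].

## 2. From covering to identification

A **covering game** consists of:

- a finite set $\Omega$ of *scenarios*, with the uniform distribution;
- a list of *probes*, each a function $\Omega\to\{0,1\}$;
- a list of *guesses*, each *correct* for some subset of $\Omega$.

Every scenario must have a correct guess. Distinct scenarios are allowed to behave identically.

An **$L$-strategy** is a decision tree over the probes, of depth at most $L$, with a list of at most $L$ guesses at each leaf. It *wins* on $\omega$ if the list reached by $\omega$ contains a guess that is correct for $\omega$.

The game is **$A$-easy** if some tree of depth at most $A$, with one guess per leaf, wins on every scenario. It is **$L$-hard** if every $L$-strategy wins with probability at most $1/2$.

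Throughout, every internal node of a tree has a child for each answer, even if no scenario reaches that child.

**Lemma 4.** From a covering game one can construct, in polynomial time, a UDT instance with $m=2|\Omega|$ hypotheses such that:

1. if the game is $A$-easy, then $\mathrm{OPT}\le A+\lceil\log m\rceil$;
2. if the game is $L$-hard, then $\mathrm{OPT}\ge L/2$.

*Proof.* Let $H=\Omega\times\{0,1\}$, and give the hypotheses distinct names of $\lceil\log m\rceil$ bits. Each probe becomes a test that ignores the second coordinate. For each guess $y$ and bit position $j$, add the test

$$T_{y,j}(\omega,z)=\mathbf 1[\,y\text{ is correct for }\omega,\text{ and bit }j\text{ of the name of }(\omega,z)\text{ is }1\,].$$

These tests separate any two hypotheses. Indeed, call them $h,h'$ so that some bit $j$ is 1 for $h$ and 0 for $h'$, and take $y$ correct for the scenario of $h$. Then $T_{y,j}(h)=1$ and $T_{y,j}(h')=0$.

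For part 1, run the easy strategy to obtain a correct guess $y$. Then read the name using the tests $T_{y,j}$.

For part 2, turn any solution tree into an $L$-strategy as follows. Walk down the tree for $L$ steps, or until reaching a leaf. Perform each probe encountered. At a test $T_{y,j}$, put $y$ on the list and follow the 0-branch.

Suppose this strategy loses on $\omega$. Then every assumed answer 0 is the true answer for both $(\omega,0)$ and $(\omega,1)$, so both hypotheses follow the whole walk. They cannot share a leaf, so both have depth at least $L$. This happens for at least half of the scenarios. ∎

## 3. The tight lower bound

**Proposition 5.** Let $G$ be a graph on $n\ge3$ vertices and let $\ell\ge2$. Put $t=\lceil\log n\rceil$ and $k=\ell+\binom\ell2$. Let $w$ be an integer with

$$2\log t\le w\le \frac{t}{2k^2}. \tag{1}$$

In time $n^{O(1)}$, with an exponent independent of $\ell$ and $w$, one can construct a UDT instance with $8t\le\log m\le14t$ and the following properties, where $B=3k\,2^w$.

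- If $G$ has an $\ell$-clique, then $\mathrm{OPT}\le B$.
- Otherwise, $\displaystyle \mathrm{OPT}\ge B\cdot\frac{\log m}{1344\,k^2w}$.

Since $w\le\log B$, the gap for fixed $\ell$ is $\Omega(\log m/\log B)$. This has the same form as the upper bound in [LLM20].

We use the parameters

$$q=2^w,\qquad D=\Big\lfloor\frac{t}{kw}\Big\rfloor,\qquad L=\frac{Dq}{8},\qquad b=2kw.$$

From (1), $k\ge3$ and $t\ge2$, we get

$$t\ge36,\qquad q\ge t^2,\qquad b\le t,\qquad kwD\le t,\qquad D\ge\frac{t}{2kw}\ge3. \tag{2}$$

In particular, $L$ is an integer.

### 3.1 Cliques as zero sums

Give the vertices distinct $t$-bit names. Let $d=\ell(\ell-1)t\le 2kt$. View a vector in $\mathbb F_2^d$ as having one $t$-bit block for each ordered pair $(i,j)$ of distinct elements of $[\ell]$. Define $k$ sets of vectors, in which all unspecified blocks are zero.

- For each $i\in[\ell]$, there is a set with one vector per vertex $u$. This vector has the name of $u$ in every block $(i,j)$.
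- For each $i<j$, there is a set with one vector per ordered pair $(u,u')$ of adjacent vertices. This vector has the name of $u$ in block $(i,j)$ and the name of $u'$ in block $(j,i)$.

Call these sets $V_1,\dots,V_k$. Choose one vector from each, and let $u_1,\dots,u_\ell$ be the chosen vertices. The sum is zero exactly when, for every $i<j$, the chosen adjacent pair is $(u_i,u_j)$. Hence

$$G\text{ has an }\ell\text{-clique}\iff v_1+\dots+v_k=0\text{ for some }v_1\in V_1,\dots,v_k\in V_k. \tag{3}$$

An *item* is a pair $(i,v)$ with $v\in V_i$. The set $I$ of items has size at most $kn^2$.

### 3.2 Tokens and guesses

Let $F$ and $K$ be the fields of sizes $q^k$ and $q^{2k}=2^b$. Both have characteristic 2. For $r\in F$, define the additive map

$$h_r:\mathbb F_2^d\to F,\qquad h_r(v)=\sum_{j=0}^{d-1}v[j]\,r^j.$$

If $v\ne0$, then $h_r(v)$ is a nonzero polynomial in $r$ of degree less than $d$. So for uniform $r$,

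$$\Pr_r[h_r(v)=0]\le d/|F|. \tag{4}$$

Fix an injection $\iota:[k]\times F\to K$. Choose $r\in F$ uniformly. Independently, choose a uniformly random polynomial $\Lambda$ over $K$ of degree at most $D$, and write $\Lambda_i(x)=\Lambda(\iota(i,x))$. By interpolation, the values $\Lambda_i(x)$ at any $D+1$ distinct pairs $(i,x)$ are independent and uniform in $K$.

The **token** of the item $(i,v)$ is

$$Y(i,v)=\Lambda_i(h_r(v)),$$

which we regard as a $b$-bit string.

The **guesses** are all tuples $y\in K^k$. A guess $y$ is **correct** if there exist $x_1,\dots,x_k\in F$ such that

$$x_1+\dots+x_k=0\qquad\text{and}\qquad \Lambda_i(x_i)=y_i\ \text{ for all }i. \tag{5}$$

A correct guess always exists, namely $(\Lambda_1(0),\dots,\Lambda_k(0))$. If $v_i\in V_i$ and $v_1+\dots+v_k=0$, then $(Y(1,v_1),\dots,Y(k,v_k))$ is correct, because $h_r$ is additive. So $k$ tokens suffice when $G$ has a clique. Otherwise, even $D$ tokens do not suffice.

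**Lemma 6.** Suppose $G$ has no $\ell$-clique. A deterministic procedure that adaptively reads at most $D$ tokens, and then outputs at most $L$ guesses, outputs a correct guess with probability at most $1/4$.

*Proof.* Represent the procedure as a full $|K|$-ary tree in which no item is read twice on a path. For a leaf $\lambda$, let $I_\lambda$ be the set of items read on its path. This set is fixed by the tree and does not depend on $(r,\Lambda)$. Since the tree is full,

$$\sum_\lambda |K|^{-|I_\lambda|}=1. \tag{6}$$

Call $r$ *good for* $\lambda$ if both of the following hold:

(a) $h_r(v)\ne h_r(v')$ whenever $(i,v)$ and $(i,v')$ are distinct items of $I_\lambda$;

(b) $h_r(v_1+\dots+v_k)\ne0$ whenever $(1,v_1),\dots,(k,v_k)$ all lie in $I_\lambda$.

There are at most $D^2+D^k$ conditions. Each requires that a nonzero vector have a nonzero hash; for (b), the vector is nonzero by (3). By (4) and (2), for each fixed $\lambda$,

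$$\Pr[r\text{ is not good for }\lambda]\le\frac{2D^kd}{q^k}\le\frac{4k\,t^{k+1}}{t^{2k}}\le\frac{4k}{t^2}\le\frac18.$$

Now fix $\lambda$ and an $r$ that is good for it. By (a), the set

$$Z=\{(i,h_r(v)):(i,v)\in I_\lambda\}$$

has exactly $|I_\lambda|\le D$ elements. The procedure reaches $\lambda$ exactly when $\Lambda$ takes prescribed values on $Z$. Given $r$, this has probability $|K|^{-|I_\lambda|}$.

Condition also on reaching $\lambda$. By $(D+1)$-wise independence, each value $\Lambda_i(x)$ with $(i,x)\notin Z$ is still uniform.

Suppose a guess $y$ on the list at $\lambda$ is correct, with witnesses $x_1,\dots,x_k$ as in (5). By (b), some pair $(i,x_i)$ lies outside $Z$. Take a union bound over the listed guesses $y$ and the pairs $(i,x)\notin Z$, for the events $\Lambda_i(x)=y_i$. The conditional probability of a correct guess is at most

$$\frac{L\,k\,|F|}{|K|}=\frac{Dk\cdot q}{8q^k}\le\frac18,$$

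since $Dk\le t\le q$.

Summing over the leaves and using (6), the probability that no guess is correct is at least

$$\sum_\lambda\frac78\cdot|K|^{-|I_\lambda|}\cdot\frac78=\frac{49}{64}>\frac34.\qquad∎$$

### 3.3 Locks

Lemma 4 adds about $\log m$ to the cost of the easy case. To make this negligible, we make each token cost about $q$ probes to read. Each item $e$ gets a random **key** $\sigma(e)\in\{0,1\}^w$, independently of $(r,\Lambda)$.

To keep the sample space small, we use the small-bias construction of [AGHP92]. Choose $\alpha,\beta$ independently and uniformly in $\mathrm{GF}(2^{4t})$, identified additively with $\mathbb F_2^{4t}$. Number the $w|I|$ key bits starting from 0, and let bit $j$ be the inner product $\langle\alpha^j,\beta\rangle$.

The parity of a nonempty set $S$ of key bits is $\langle\sum_{j\in S}\alpha^j,\beta\rangle$. Given $\alpha$, this parity is uniform unless $\alpha$ is a root of $\sum_{j\in S}X^j$. Since $w|I|\le t\,2^{2t}\le2^{3t}$, we obtain

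$$\big|\mathbb E(-1)^{\text{parity}}\big|\le \frac{w|I|}{2^{4t}}\le2^{-t}\le q^{-D}.$$

Expand the indicator of a pattern of $wD$ bits into parities. For any distinct items $e_1,\dots,e_D$ and any $a_1,\dots,a_D\in\{0,1\}^w$, this gives

$$\Pr[\sigma(e_1)=a_1,\dots,\sigma(e_D)=a_D]\le2q^{-D}. \tag{7}$$

**The covering game.** The scenarios are the tuples $(r,\Lambda,\alpha,\beta)$. The guesses are those of §3.2. For each item $e$ and each $a\in\{0,1\}^w$, there are probes

$$P_{e,a,0}=\mathbf 1[\sigma(e)=a],$$

$$P_{e,a,j}=\mathbf 1[\sigma(e)=a\text{ and bit }j\text{ of }Y(e)\text{ is }1]\qquad(1\le j\le b).$$

In a run of a strategy, the first probe of the form $P_{e,\sigma(e),j}$ is said to **open** $e$. All earlier probes on $e$ return 0. Thus, once the tokens are fixed, the run follows a predictable backbone between openings, and it is determined by the times at which the openings occur.

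**Lemma 7.** An $L$-strategy opens at least $D$ items with probability at most $1/4$.

*Proof.* Fix $(r,\Lambda)$, and hence all tokens. For each $D$-element set $S\subseteq[L]$, simulate the strategy through step $\max S$ without access to $\sigma$. Maintain a table of declared keys, initially empty. Process a probe $P_{e,a,j}$ as follows.

1. If the current step belongs to $S$, declare $\sigma(e)=a$. Abort if $e$ already had a declared key.
2. If $e$ now has a declared key, compute the answer from that key and $Y(e)$. Otherwise answer 0.

Also abort if the strategy ends before step $\max S$. A simulation that does not abort declares keys for $D$ distinct items, and these declarations do not depend on $\sigma$.

Suppose the first $D$ openings of the real run occur exactly at the steps in $S$. By induction on the steps, the simulation agrees with the real run, does not abort, and makes only true declarations. By (7), this event has probability at most $2q^{-D}$. A union bound over $S$ gives

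$$2\binom LD q^{-D}\le2\Big(\frac{3L}{Dq}\Big)^D=2\Big(\frac38\Big)^D\le\frac14.\qquad∎$$

### 3.4 Proof of Proposition 5

**Size.** By (2),

$$8t\le\log|\Omega|=kw+2kw(D+1)+8t\le13t.$$

So $m=2|\Omega|$ satisfies $8t\le\log m\le14t\le q$.

There are $|I|\,q\,(b+1)=2^{O(t)}$ probes. By (1), there are $|K|^k=2^{2k^2w}\le2^t$ guesses. Correctness of a guess can be checked by enumerating the $|F|^k\le2^t$ tuples in (5). The fields can be constructed by exhaustive search in time $2^{O(t)}$.

All these implied constants are absolute. Hence the game, and the UDT instance from Lemma 4, can be constructed in time $n^{O(1)}$.

**If $G$ has an $\ell$-clique.** Fix $v_1,\dots,v_k$ as in (3). For each item $(i,v_i)$, find its key with at most $q$ probes and read its token with $b$ more. Then guess the tuple of these $k$ tokens. This always wins, and it uses at most $k(q+b)\le2kq$ probes. The game is therefore $2kq$-easy, and Lemma 4 gives

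$$\mathrm{OPT}\le2kq+q\le B.$$

**If $G$ has no $\ell$-clique.** Take any $L$-strategy and fix $(\alpha,\beta)$. With the keys fixed, we can simulate the strategy by reading the token of each item when it is opened. If a $D$-th item is about to be opened, stop with an empty list.

This simulation is a procedure as in Lemma 6, and $(r,\Lambda)$ is independent of the keys. So the probability that the strategy wins while opening fewer than $D$ items is at most $1/4$. By Lemma 7, its total winning probability is at most $1/2$.

The game is therefore $L$-hard, and Lemma 4 gives

$$\mathrm{OPT}\ge\frac{Dq}{16}=B\cdot\frac{D}{48k}\ge B\cdot\frac{t}{96k^2w}\ge B\cdot\frac{\log m}{1344\,k^2w}.\qquad∎$$

### 3.5 Proof of Theorem 1

Suppose a polynomial-time algorithm has ratio $\rho(m)=o(\log m/\log\log m)$. Fix $\ell$ and take $w=\lceil2\log t\rceil$. Condition (1) holds for all large $n$. Since $w\le3\log t\le3\log\log m$, the gap in Proposition 5 is at least

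$$\frac{\log m}{4032\,k^2\log\log m}.$$

As $m\ge n$, this exceeds $\rho(m)$ for all $n$ above some threshold $n_0(\ell)$. The cost of the algorithm's tree then decides whether $G$ has an $\ell$-clique. Smaller graphs are handled by brute force. Thus there is a single constant $c$ such that, for every fixed $\ell$, the $\ell$-Clique problem can be solved in time $O(n^c)$.

This contradicts ETH by a standard argument [CHKX06]. To 3-color an $N$-vertex graph, split its vertices into $\ell$ nearly equal groups. Then look for an $\ell$-clique in the compatibility graph of the proper colorings of the groups, which has at most $\ell\,3^{\lceil N/\ell\rceil}$ vertices. Since $\ell$ is arbitrary, this solves 3-Coloring in time $O(2^{\varepsilon N})$ for every $\varepsilon>0$, which ETH forbids [IPZ01].

Finally, suppose $\rho(m)\le\log m/(f(m)\log\log m)$ with $f$ computable, nondecreasing and unbounded. Then $n_0(\ell)$ is computable, so the procedure above is a fixed-parameter algorithm for Clique. Since Clique is W[1]-complete, $\mathrm{FPT}=\mathrm{W[1]}$. ∎

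## 4. Every constant factor is NP-hard

We use the standard hardness of Label Cover [ALMSS98, Raz98]; see [Fei98] for regularity. An instance is a simple biregular bipartite graph with a map $\pi_e:\Sigma\to\Sigma$ on each edge. A labeling of the vertices by $\Sigma$ satisfies $e=(u,v)$ if $\pi_e$ sends the label of $u$ to the label of $v$.

> For every $\gamma>0$ there is a finite alphabet $\Sigma$ for which it is NP-hard to distinguish instances where some labeling satisfies all edges from instances where every labeling satisfies at most a $\gamma$ fraction.

The next lemma is the reduction of [LY94]. We include the proof because we need its guarantee on the uncovered fraction.

**Lemma 8.** For every integer $C\ge1$ there is $\delta>0$ such that the following problem is NP-hard. Given a set system on a universe $U$ and an integer $s\ge\log(2|U|)$, distinguish between:

- **Yes:** some $s$ sets cover $U$;
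- **No:** any collection of at most $Cs$ sets leaves at least $\delta|U|$ elements uncovered.

*Proof.* Start from Label Cover with $\gamma=1/(16C^2)$. Equalize the two sides by duplicating all vertices of each side equally often, and replace each edge by all edges between the copies of its endpoints. The optimum fraction is unchanged, as one sees by choosing a random copy of each vertex. The graph is now regular. Let $s$ be its number of vertices and $E$ its edge set.

Put $U=E\times\{0,1\}^\Sigma$. For left vertices $u$, right vertices $v$ and labels $a$, define

$$S_{u,a}=\{(e,z):u\in e,\ z_{\pi_e(a)}=1\},\qquad S_{v,a}=\{(e,z):v\in e,\ z_a=0\}.$$

Since $|U|\le s^22^{|\Sigma|}$, we can ensure $s\ge\log(2|U|)$ by taking a constant number of disjoint copies of the graph. A labeling that satisfies all edges gives a cover by $s$ sets.

In the No case, take at most $Cs$ sets. They assign a list of labels to each vertex. By regularity, the two lists on an edge have total length at most $2C$ on average. Call an edge *light* if this total is at most $4C$. At least half of the edges are light.

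Call $e=(u,v)$ *consistent* if $\pi_e$ maps some label on the list of $u$ into the list of $v$. Choosing a random label from each nonempty list satisfies each light consistent edge with probability at least $1/(4C^2)$. So at most a $4C^2\gamma=1/4$ fraction of the edges are light and consistent.

At least a quarter of the edges are therefore light and inconsistent. For such an edge $e=(u,v)$, the element $(e,z)$ is uncovered whenever $z$ is 0 on the image of the list of $u$ and 1 on the list of $v$. These are at most $4C$ compatible conditions on $z$. Hence $\delta=2^{-4C-2}$ works. ∎

**Proof of Theorem 2.** Fix $C$ and take an instance from Lemma 8. Choose a constant $J\ge16$, divisible by 8, with $(1+\delta)^{J/8}\ge C$. In this section, put

$$q=Js,\qquad L=CJs/8.$$

A scenario consists of elements $u_1,\dots,u_J\in U$, a string $x\in\{0,1\}^J$, and a key $\sigma\in[q]$. The guesses are the pairs $(y,a)\in\{0,1\}^J\times[q]$, and the only correct guess is $(x,\sigma)$. There are two kinds of probes:

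- for each $i\in[J]$ and each set $S$, the *set probe* $\mathbf 1[x_i=1\text{ and }u_i\in S]$;
- for each guess $(y,a)$, the *key probe* $\mathbf 1[(x,\sigma)=(y,a)]$.

Since $J$ is constant, the game has polynomial size. Lemma 4 produces $m=2q(2|U|)^J$ hypotheses. We have $\log m\le1+\log q+Js\le2Js$.

**Yes case.** Probing the $s$ sets of a cover in coordinate $i$ reveals $x_i$. So $Js$ set probes reveal $x$, and $q$ key probes then reveal $\sigma$. The game is $2Js$-easy, and $\mathrm{OPT}\le4Js$.

**No case.** Take an $L$-strategy. Replace each key probe by adding the corresponding guess to the list and following the 0-branch. The new strategy makes at most $L$ set probes and lists at most $2L$ guesses. It wins whenever the old one does: either some added guess is correct, or it reaches the same leaf as before.

Condition on reaching a particular leaf of the new strategy. Each set probe depends on a single pair $(u_i,x_i)$. So these pairs remain independent, and $\sigma$ remains uniform and independent of them.

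Call coordinate $i$ *blank* at this leaf if it was probed at most $Cs$ times and all the answers were 0. For a blank coordinate, the probed sets leave a fraction $\mu\in[\delta,1]$ of $U$ uncovered. The conditional probabilities of $x_i=0$ and $x_i=1$ are then $1/(1+\mu)$ and $\mu/(1+\mu)$. Both are at most $1/(1+\delta)$.

Hence, at a leaf with at least $J/8$ blank coordinates, the conditional winning probability is at most

$$\frac{2L}{q}(1+\delta)^{-J/8}=\frac C4(1+\delta)^{-J/8}\le\frac14.$$

On any path, at most $L/(Cs)=J/8$ coordinates are probed more than $Cs$ times. A coordinate with $x_i=0$ always answers 0. So whenever $x$ has at least $J/4$ zeros, the leaf reached has at least $J/8$ blank coordinates. By Chebyshev's inequality, $x$ has fewer than $J/4$ zeros with probability at most $4/J\le1/4$.

The total winning probability is thus at most $1/2$. The game is $L$-hard, and $\mathrm{OPT}\ge CJs/16$.

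The gap between the two cases is $C/64$, and $C$ was arbitrary. ∎

## 5. Proof of Corollary 3

For each problem, we convert a covering game into an instance whose optimum is at most $A+1$ if the game is $A$-easy, and at least $L/2$ if it is $L$-hard. The proofs of Theorems 1 and 2 then apply with this conversion in place of Lemma 4. Identical scenarios may be merged by adding their probabilities. This only decreases their number, which is harmless because the approximation ratio can be assumed nondecreasing.

**Min-Sum Set Cover with Feedback** [CGMT23]. A policy selects unit-cost elements, observing scenario-dependent feedback from each, until it selects one that covers the realized scenario.

Make each probe an element that covers nothing and whose feedback is the probe's value. Make each guess an element that covers the scenarios for which it is correct and gives no other feedback. An $A$-easy game has a policy of cost at most $A+1$.

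Conversely, run any policy for $L$ steps, listing its guesses and assuming that they all fail. This defines an $L$-strategy. Whenever the strategy loses, the policy pays at least $L$.

**Pandora's Box** [CGMT23]. A policy opens boxes adaptively and may stop at any time. It pays the opening costs plus the smallest value it has seen.

Use one unit-cost box for each probe and each guess. The box for probe $P$ has value $L+P(\omega)$. The box for a guess has value 0 if the guess is correct and $L$ otherwise. An $A$-easy game again has a policy of cost at most $A+1$.

Convert any policy into an $L$-strategy as above. Whenever the strategy loses, the policy either opens at least $L$ boxes or stops with a value of at least $L$.

**Scenario Submodular Cover** [GHKL16]. A policy selects items and observes their states until a monotone submodular utility reaches its goal $Q$.

Use the probes and guesses as unit-cost items. Add one item of cost $L$ whose state is the same in all scenarios. The utility is 1 if the extra item or a guess in state "correct" has been selected, and 0 otherwise. It is monotone and submodular. It also equals $Q=1$ on every full assignment of states, as [GHKL16] requires. The same two bounds follow, since a policy that selects the extra item pays at least $L$. ∎

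**What remains open.** We do not determine the leading constant for UDT. For tests with unboundedly many outcomes, and for the problems in Corollary 3, a factor of $\log\log m$ remains between our lower bound and the known upper bounds.
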